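\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\sA}{\mathcal A}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sH}{\mathcal H}
\newcommand{\sL}{\mathcal L}
\newcommand{\sM}{\mathcal M}
\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathcal O}
\newcommand{\sP}{\mathcal P}
\newcommand{\sS}{\mathcal S}
\newcommand{\sT}{\mathcal T}
\newcommand{\sV}{\mathcal V}
\newcommand{\TT}{\mathbb T}
\newcommand{\ov}{\overline}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Art}{\operatorname{Art}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gal}{\operatorname{Gal}}
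\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\Cusp}{\operatorname{Cusp}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\pH}{{}^p\!\mathcal H}

\begin{document}
\title{Non-abelian reciprocity with modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\emph{Abstract.}
Let $X$ be a variety over a finite field, fibred in smooth projective curves, and let $D$ be a horizontal divisor. We show that a fibrewise irreducible local system of any rank on $X\setminus D$ has conductor bounded by $D$ if and only if it is the eigenvalue of a perverse Hecke eigensheaf on the stack of vector bundles with modulus $D$. The ramification may be arbitrarily wild. We deduce a sheaf-theoretic Langlands correspondence with modulus for function fields of every dimension. For curves, every newform with geometrically irreducible parameter is the trace function of a Hecke eigensheaf.
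\end{quote}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
A reciprocity law with modulus attaches to a Galois representation an object living on a class group, and matches the ramification of the former with the modulus of the latter. In rank one, such laws are known for varieties of all dimensions over a finite field. Kato and Saito \cite{KS} constructed the reciprocity map, and Kerz--Saito \cite{KeS} and Gupta--Krishna \cite{GK} proved versions with a fixed modulus.

In higher rank, one has Lafforgue's theorem \cite{Laf} for curves. Correspondences in higher dimension have been proposed (see \cite{Kap}), but they remain conjectural. There is, however, a natural place to look for one. After an extension of the base, any variety is birational to a family of curves. The class groups with modulus of these curves fit together into the relative generalized Picard scheme, and a character becomes a sheaf on it. The analogue of this scheme in rank $r$ is a stack of vector bundles.

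We fix the following set-up. Let $k$ be a finite field and $B$ a smooth connected $k$-variety with function field $F$. We allow $B=\operatorname{Spec}(k)$. Let $X\to B$ be a smooth projective family of geometrically connected curves of genus $g$. Let $D\neq 0$ be an effective divisor supported on disjoint sections, and let $U=X\setminus D$. We assume that $U\to B$ has a section $s$. Let
\[
\Bun=\Bun_r(X|D)=\coprod_{d\in\mathbb Z}\Bun^d
\]
be the $B$-stack of rank $r$ vector bundles $E$ on the fibres of $X$, equipped with a surjection $E\to\sO_D$. For a lisse $\ell$-adic sheaf $\tau$ on $U$, let $\Art(\tau)$ be the Artin conductor divisor of its restriction to $U_{\ov F}$. We call $\tau$ \emph{fibrewise irreducible} if it is irreducible on every geometric fibre.

\begin{ques}\label{ques:main}
Is every fibrewise irreducible $\tau$ of rank $r$ with $\Art(\tau)\le D$ the eigenvalue of a Hecke eigensheaf on $\Bun_r(X|D)$? Do all cuspidal eigenforms of sheaf-theoretic origin arise in this way?
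\end{ques}

When $B$ is a point, the first part is the ramified form of the geometric Langlands conjecture of Drinfeld and Laumon \cite{Lau1}.

\subsection{Main results}
We answer both parts positively, with no condition on the ramification. Our Hecke eigensheaves are, by definition, perverse and simple in each degree (Definition~\ref{defn:eigen}).

\begin{thm}\label{thm:main-1}
Let $\tau$ be a fibrewise irreducible lisse sheaf of rank $r$ on $U$. The following are equivalent.
\begin{enumerate}
\item $\Art(\tau)\le D$.
\item There is a Hecke eigensheaf on $\Bun_r(X|D)$ with eigenvalue $\tau$ whose support dominates $B$.
\end{enumerate}
\end{thm}

By a \emph{base change}, we mean a dominant quasi-finite map $B'\to B$ from a smooth connected variety, with an embedding $k(B')\subset\ov F$ over $F$. A \emph{model} of a sheaf over $\ov F$ is a complex over some $B'$ which restricts to it.

Let $\Loc_r(X|D)$ be the set of isomorphism classes of irreducible lisse sheaves on $U_{\ov F}$ of rank $r$ and conductor $D$ which have a model. Every irreducible constituent over $\ov F$ of a lisse sheaf on $U$ has a model (Lemma~\ref{lem:model}).

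Let $\Cusp_r(X|D)$ be the set of isomorphism classes of simple perverse sheaves on $\Bun^0_{\ov F}$ having a model $\sF$ with the following property. For each closed point $b\in B'$, there is a cuspidal automorphic representation $\pi_b$ of $\GL_r$ over the function field of $X_b$, of conductor $D_b$, such that for every finite extension $\kappa/k(b)$:
\begin{itemize}
\item the base change of $\pi_b$ to $\kappa$ is cuspidal;
\item the trace function of $\sF$ on $\Bun^0_b(\kappa)$ is a multiple of the degree zero part of the newform of this base change.
\end{itemize}
No local system on $U$ enters this definition.

\begin{thm}\label{thm:main-2}
There is a bijection
\[
\Loc_r(X|D)\xrightarrow{\ \cong\ }\Cusp_r(X|D),\qquad \tau\mapsto\Aut^0_\tau,
\]
where $\Aut^0_\tau$ is the degree zero part of a Hecke eigensheaf with eigenvalue $\tau$. For suitable models, $\tau_b$ and $\pi_b$ are matched by Lafforgue's correspondence, up to a constant twist, at every closed point $b$.
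\end{thm}

For curves over $k$, no extension of the base is needed. The normalized trace function $\phi_\sF$ and the notion of parameter are defined in \S\ref{sec:eigen}.

\begin{cor}\label{cor:curves}
Let $B=\operatorname{Spec}(k)$ and let $\tau$ be geometrically irreducible.
\begin{enumerate}
\item The space of cusp forms of level $D$ with parameter $\tau$ is spanned by the functions $\phi_\sF$, where $\sF$ runs through the Hecke eigensheaves with eigenvalue $\tau$.
\item If $\Art(\tau)=D$, then any such $\sF$ is geometrically simple in each degree, and $\phi_\sF$ is a nonzero multiple of the newform over every finite extension of $k$.
\end{enumerate}
\end{cor}

\subsection{Comparison with earlier work}
For unramified local systems, eigensheaves were constructed by Drinfeld \cite{Dr1} in rank two, and by Frenkel--Gaitsgory--Vilonen \cite{FGV} and Gaitsgory \cite{Gai} in all ranks. Unipotent ramification was treated by Drinfeld \cite{Dr2} in rank two and by Heinloth \cite{Hei} in rank at most three. The preprints \cite{OAI} treat Zariski dense parameters with tame unipotent monodromy in genus at least two. F{\ae}rgeman \cite{Fae} treats regular singular connections in characteristic zero. With wild ramification and $r\ge2$, the constructions known to us concern rigid local systems, such as the Kloosterman sheaves of \cite{HNY}.

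Several of these works allow other groups, or local systems which do not descend to a finitely generated field. We treat neither. Our correspondence also depends on a fibration and bounds only the horizontal ramification. Its rank one case therefore does not contain the theorems of \cite{KS,KeS,GK}.

Two ideas are borrowed. The averaging operators of \S\ref{sec:forms}, and their analysis through Lafforgue's theorem, come from \cite[\S\S2, 10]{FGV}. Comparing the actions of the symmetric group along the diagonal is an idea from \cite{Gai}, where the local system has rank greater than $r$. The new point is a criterion in the case of equal ranks (Proposition~\ref{prop:criterion}). It promotes a single Jordan--H\"older constituent to a Hecke eigensheaf, and it needs no geometric analysis at the ramified points.

\subsection{Organization of the paper}
In \S\ref{sec:perv}, we collect facts about perverse sheaves in families, and in \S\ref{sec:hecke} we recall the Hecke functors. The criterion is proved in \S\ref{sec:crit}. In \S\ref{sec:forms}, we construct complexes which satisfy the Hecke equation in the Grothendieck group. We deduce the main results in \S\ref{sec:rec}.

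\subsection{Notation}
We fix a prime $\ell$ invertible in $k$ and identify $\Lambda=\ov{\mathbb Q}_\ell$ with $\mathbb C$. Products of $B$-stacks, and external products $\boxtimes$, are taken over $B$. All our stacks are increasing unions of open substacks $[Y/\GL_N]$ with $Y$ of finite type. A \emph{complex} has coefficients in $\Lambda$ and is bounded and constructible on each of these. Its \emph{constituents} are the simple subquotients of its perverse cohomology sheaves $\pH^i$. When speaking of constituents or of simplicity, we omit the evident shifts. The trace function of $\sM$ is denoted by $t_\sM$.

We write $\sym\colon U^n\to U^{(n)}$ for the map to the symmetric power and $U^{(n)}_\circ$ for the locus of reduced divisors. We let $\tau^{(n)}=(\sym_*\tau^{\boxtimes n})^{S_n}$.

\section{Perverse sheaves in families}\label{sec:perv}
This section lists the standard results that we use and proves three elementary lemmas.

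\subsection{Traces and weights}\label{sec:facts}
\begin{enumerate}
\item[(P1)] On a stack of finite type, the trace functions over all finite extensions of $k$ determine the class of a complex in the Grothendieck group. This is \cite[Th\'eor\`eme~1.1.2]{Lau2}, applied to the $\GL_N$-torsor $Y$.
\item[(P2)] Every simple perverse sheaf is pure up to a constant twist (\cite[\S VII]{Laf}, \cite{Del2}). We simply say that it is pure. Smooth pull-backs and projective direct images preserve purity. Over $\ov k$, a pure complex is a direct sum of shifted simple perverse sheaves, and the relative hard Lefschetz theorem holds (\cite[\S5]{BBD}, \cite{Sun}).
\item[(P3)] The sheaves $\pH^i$ of a pure complex have distinct weights. Hence its constituents can be read off from its class.
\item[(P4)] Given a complex on a $B$-stack of finite type, we can shrink $B$ so that restriction to the fibres commutes with its perverse cohomology and preserves its purity and its non-vanishing. We can also arrange that lissity, geometric irreducibility and the conductor of a sheaf on $U$ are the same on all fibres. This follows from generic base change \cite{Del1} and from \cite{Lau3}.
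\end{enumerate}
The splittings in (P2) can be chosen compatibly on the open substacks of finite type, because the Hom groups there are finite-dimensional. For a complex equivariant under a finite group, averaging gives a decomposition into shifted simple equivariant perverse sheaves.

\subsection{Twisting by a local system}

\begin{lem}\label{lem:twist}
Let $\pi\colon Z\to Y$ be smooth and schematic with geometrically connected fibres of dimension $n$. Let $\sL$ be a lisse sheaf on $Z$ which is irreducible on every geometric fibre. Then $\sG\mapsto\sL\otimes\pi^*\sG[n]$ is exact and fully faithful on perverse sheaves and preserves simple objects, both over $k$ and over $\ov k$. A perverse sheaf which lies in its essential image over $\ov k$ does so over $k$.
\end{lem}
\begin{proof}
The functor is exact and has left adjoint $\sP\mapsto\pH^n(\pi_!(\sL^\vee\otimes\sP))(n)$. The complex $\pi_!\End(\sL)(n)[2n]$ lies in degrees $\le0$, and the trace identifies its degree zero cohomology with $\Lambda$ by Schur's lemma. By the projection formula, the counit is an isomorphism. This gives full faithfulness. The last assertion follows because one can test over $\ov k$ whether the unit is an isomorphism.

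The functor commutes with intermediate extension. For simplicity, we can therefore assume that $Y$ is smooth and $\sG$ is lisse and irreducible. On each geometric fibre, a lisse subsheaf of $\sL\otimes\pi^*\sG$ is the tensor product of $\sL$ with a subspace of the stalk of $\sG$. These subspaces are stable under monodromy, so they are zero or everything.
\end{proof}

If $\tau$ is fibrewise irreducible, the lemma applies to $\tau^{\boxtimes n}$ on $U^n$ and to $\tau^{(n)}$ on $U^{(n)}_\circ$.

\subsection{Models}

\begin{lem}\label{lem:model}
Let $\sF$ be a complex on a $B$-stack $Z$, and let $\sS$ be a constituent of $\sF_{\ov F}$. After a base change, there is a lisse sheaf $W$ on $B$ such that some constituent of $\sF\otimes W^\vee$ is a model of $\sS$.
\end{lem}
\begin{proof}
We may pass to a base change, a constituent of $\sF$ and a locally closed substack. By Clifford's theorem, we can thus assume that $Z\to B$ is smooth with geometrically connected fibres and a section $z$, that $\sF$ is lisse, and that $\sF_{\ov F}=\sS\otimes W$ for a vector space $W$.

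The group $\pi_1(B)$ acts on $\sF_z=\sS_z\otimes W$ and normalizes the algebra $\End(\sS_z)$ spanned by $\pi_1(Z_{\ov F})$. We get a continuous map $\pi_1(B)\to\operatorname{PGL}(\sS_z)$. It lifts to $\operatorname{SL}(\sS_z)$ on an open subgroup, since the two $\ell$-adic groups are locally isomorphic. After a base change, $\pi_1(B)$ therefore acts on both tensor factors. Now $\sS_z$ is a representation of $\pi_1(Z_F)=\pi_1(Z_{\ov F})\rtimes\Gal(\ov F/F)$. It embeds in $\sF_z\otimes W^\vee$, and hence defines a lisse subsheaf of $\sF\otimes W^\vee$.
\end{proof}

\begin{lem}\label{lem:prop}
Let $\sF,\sF'$ be models of simple perverse sheaves $\sS,\sS'$ on $Z_{\ov F}$. Suppose that $t_\sF$ and $t_{\sF'}$ are linearly dependent on $Z_b(\kappa)$ for every finite field $\kappa$ and every $b\in B(\kappa)$. Then $\sS\cong\sS'$.
\end{lem}
\begin{proof}
We restrict to an open substack of finite type on which $\sS$ and $\sS'$ are nonzero. By (P1), we have $[\sF\boxtimes\sF']=[\sF'\boxtimes\sF]$. Hence the simple perverse sheaves $\sS\boxtimes\sS'$ and $\sS'\boxtimes\sS$ are isomorphic.
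\end{proof}

\section{Hecke functors with modulus}\label{sec:hecke}
We recall the Hecke functors. They modify a bundle only at points of $U$, so the modulus does not affect their formal properties.

\subsection{Modifications}
Let $\sH^n$ classify the inclusions $E'\subset E$, where $E\in\Bun$ and $E/E'$ has length $n$ and is supported in $U$. The bundle $E'$ inherits the level structure. Let $h\colon\sH^n\to\Bun$ be the smooth map which remembers $E'$. Let $h'\colon\sH^n\to U^{(n)}\times\Bun$ be the projective map which remembers $E$ and the divisor of $E/E'$. We set
\[
T^{(n)}=h'_*h^*,\qquad H=T^{(1)}[r-1].
\]
We insert no Tate twist. The $n$-th iterate $H^n$ takes complexes on $\Bun^d$ to complexes on $U^n\times\Bun^{d+n}$ and preserves purity.

\subsection{The Satake action}
Let $V$ be the standard representation of $\GL_r$ over $\Lambda$, and let $\sM_U$ denote the pull-back of $\sM$ to $U\times\Bun$. The geometric Satake equivalence \cite{MV} gives the following (see also \cite[\S1]{FGV}).
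\begin{enumerate}
\item[(H1)] For every $U$-scheme $Z$, the representations of $\GL_r$ act monoidally on the complexes on $Z\times\Bun$. We write $W*\sN$ for this action. It commutes with pull-back in $Z$ and with tensoring by lisse sheaves on $Z$. One has $H\sM=V*\sM_U$. Up to a Tate twist, $\det V*\sM_U$ is the pull-back of $\sM$ along $(x,E)\mapsto E(-x)$.
\item[(H2)] The complex $H^n\sM$ is $S_n$-equivariant, compatibly with the inclusions $S_m\subset S_n$. Its restriction to the diagonal is $V^{\otimes n}*\sM_U$ with the permutation action. One has
\[
(\sym_*H^n\sM)^{S_n}=T^{(n)}\sM[n(r-1)].
\]
\end{enumerate}
In particular, $W^\vee*(-)$ is right adjoint to $W*(-)$. Also, $H$ kills no nonzero complex, because $\sM_U$ is a direct summand of $V^\vee*H\sM$.

\subsection{Eigensheaves and their traces}\label{sec:eigen}

\begin{defn}\label{defn:eigen}
A \emph{Hecke eigensheaf} with eigenvalue $\tau$ consists of simple perverse sheaves $\sF_d$ on $\Bun^d$, for $d\in\mathbb Z$, and isomorphisms $H\sF_d\cong\tau\boxtimes\sF_{d+1}$ whose iterates $H^n\sF_d\cong\tau^{\boxtimes n}\boxtimes\sF_{d+n}$ are $S_n$-equivariant.
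\end{defn}

Let $b\in B(\kappa)$ with $\kappa$ finite. For an effective divisor $Z$ on $U_b$ and a function $\phi$ on $\Bun_b(\kappa)$, we let $T_Z\phi(E)$ be the sum of $\phi(E')$ over all $E'\subset E$ such that $E/E'$ has divisor $Z$. We say that $\phi$ has \emph{parameter} $\rho$, a lisse Weil sheaf of rank $r$ on $U_b$, if
\begin{equation}\label{eqn:param}
T_Z\phi=t_{\rho^{(n)}}(Z)\,\phi\qquad\text{for all $n$ and all $Z$ of degree $n$.}
\end{equation}
By Tamagawa's identity, this says that $\phi$ is a Hecke eigenfunction whose Satake parameters are the Frobenius eigenvalues of a fixed Tate twist of $\rho$. If $\sF$ is a Hecke eigensheaf with eigenvalue $\tau$, then (H2) shows that
\[
\phi_\sF(E)=(-1)^{(r-1)\deg E}\,t_\sF(E)
\]
has parameter $\tau_b$.

\section{A criterion for the Hecke property}\label{sec:crit}
We fix a fibrewise irreducible $\tau$ of rank $r$. The goal of this section is to show that one occurrence of $\tau^{(r)}$ in a Hecke transform forces the full Hecke property. No automorphic input is used here.

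\subsection{Cramer's rule}
The next lemma imitates the proof that a matrix with invertible determinant has a left inverse.

\begin{lem}\label{lem:cramer}
Let $\sS$ and $\sG$ be complexes on $\Bun_{\ov k}$, and let
\[
\beta\colon H^r\sS\to\tau^{\boxtimes r}\boxtimes\sG
\]
be an $S_r$-equivariant map. Suppose that the sign part
\[
\det\beta\colon\det V*\sS_U\to\det\tau\boxtimes\sG
\]
of its restriction to the diagonal is an isomorphism. Then $H\sS$ is a direct summand of $\tau\boxtimes\sM$ for some complex $\sM$.
\end{lem}
\begin{proof}
Let $W=V^{\otimes(r-1)}$ and $\sN=W^\vee*(\tau^{\otimes(r-1)}\boxtimes\sG)$. Let $p_1,p_2\colon U^2\times\Bun\to U\times\Bun$ be the projections. We pull back $\beta$ along $(x,y)\mapsto(x,y,\dots,y)$ and move $W$ to the right by adjunction. This gives a map
\[
\beta'\colon p_1^*H\sS\to p_1^*\tau\otimes p_2^*\sN .
\]
Let $\sM$ be the direct image of $\sN$ on $\Bun$. By smooth base change and the projection formula, $p_{1*}(p_1^*\tau\otimes p_2^*\sN)=\tau\boxtimes\sM$. Hence $\beta'$ factors through $p_1^*\gamma$ for a map $\gamma\colon H\sS\to\tau\boxtimes\sM$.

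We restrict to $x=y$ and project $\tau^{\otimes r}$ onto $\det\tau$. We obtain
\[
H\sS\xrightarrow{\gamma}\tau\boxtimes\sM\to W^\vee*(\tau^{\otimes r}\boxtimes\sG)\to W^\vee*(\det\tau\boxtimes\sG).
\]
Since $\beta$ is equivariant, antisymmetrizing in $\tau$ after $\beta$ is the same as antisymmetrizing in $V$ before $\beta$. So the above composite equals
\[
V*\sS_U\to(W^\vee\otimes\det V)*\sS_U\xrightarrow{W^\vee*\det\beta}W^\vee*(\det\tau\boxtimes\sG).
\]
The first arrow comes from the map $V\to W^\vee\otimes\det V$ adjoint to the wedge product. This is a nonzero map from an irreducible representation, hence split injective. The second arrow is an isomorphism. It follows that $\gamma$ is split injective.
\end{proof}

\subsection{The criterion}

\begin{prop}\label{prop:criterion}
Let $\sG$ be a simple perverse sheaf on $\Bun^d$. Suppose that $\tau^{(r)}\boxtimes\sG$ is a constituent of $T^{(r)}\sA$ on $U^{(r)}_\circ\times\Bun$ for some complex $\sA$. Then $\sG$ is the degree $d$ part of a Hecke eigensheaf with eigenvalue $\tau$.
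\end{prop}
\begin{proof}
By d\'evissage, we can replace $\sA$ by one of its constituents $\sF$. Then $H^r\sF$ is pure. By (H2), one of its perverse cohomology sheaves has $\tau^{\boxtimes r}\boxtimes\sG$ as an equivariant subquotient away from the diagonals. Since $\tau^{\boxtimes r}\boxtimes\sG$ is simple, the same holds on all of $U^r\times\Bun$. We index the objects below by their degree relative to $\sF$.

\emph{Step 1.} Call a complex $\sM$ \emph{isotypic} if every constituent of $H\sM$ over $\ov k$ has the form $\tau\boxtimes\sP$. We show that $\sF$ is isotypic.

By (P2), some simple summand $\sS$ of $\sF_{\ov k}$ admits an equivariantly split surjection
\[
\beta\colon H^r\sS\to\tau^{\boxtimes r}\boxtimes\sG'
\]
with $\sG'\ne0$. Then $\det\beta$ is a split surjection. Its source is simple up to a shift, by (H1) and Lemma~\ref{lem:twist}. So $\det\beta$ is an isomorphism. Lemmas~\ref{lem:cramer} and~\ref{lem:twist} show that $\sS$ is isotypic. The other summands of $\sF_{\ov k}$ are Galois conjugates of $\sS$, so they are isotypic too.

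\emph{Step 2.} Over $\ov k$, we now have $H\sF\cong\tau\boxtimes\sM$, where $\sM$ is a sum of shifted pure perverse sheaves. We compare $H^2\sF$ with its transpose and restrict one variable to the section $s$. This gives
\[
s^*\tau\otimes H\sM\cong\tau\boxtimes s^*H\sM .
\]
Tensoring with $s^*\tau^\vee$ shows that $\sM$ is isotypic. By induction and Lemma~\ref{lem:twist}, there are perverse sheaves $\sF_n$ over $k$, with an action of $S_n$, such that
\[
\bigoplus_i\pH^i(H^n\sF)\cong\tau^{\boxtimes n}\boxtimes\sF_n[n].
\]
Over $\ov k$, the complex $H\sF_n$ agrees with $\tau\boxtimes\sF_{n+1}$ up to shifting its summands. Since $H$ kills nothing, the length of $\sF_n$ over $\ov k$ is non-decreasing in $n$.

\emph{Step 3.} We restrict to the diagonal of $U^r$. In view of the form of the sheaves $\pH^i(H^r\sF)$, this restriction commutes with perverse cohomology up to a fixed shift. Taking sign parts, we get
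\[
(\tau^{\otimes r}\boxtimes\sF_r)^{\rm sgn}\cong\det V*\sF_U,
\]
and the right side is simple. As $\tau$ has rank $r$, every irreducible representation of $S_r$ occurs in $\tau^{\otimes r}$. Hence every nonzero equivariant subquotient of $\sF_r$ contributes to the left side. One such subquotient is $\sG$ with the trivial action. We conclude that
\begin{equation}\label{eqn:period}
\sF_r\cong\sG,\qquad \det V*\sF_U\cong\det\tau\boxtimes\sF_r .
\end{equation}

\emph{Step 4.} By \eqref{eqn:period}, $\sF_0=\sF$ and $\sF_r$ have the same length over $\ov k$. So this length is constant for $0\le n\le r$. If $n<r$ and $\sS$ is a simple summand of $\sF_n$ over $\ov k$, it follows that $H\sS$ lies in a single perverse degree. Now $H\sS[1]=h'_*(h^*\sS[r])$, and $h^*\sS[r]$ is pure and perverse. By the hard Lefschetz theorem, $H\sS[1]$ is perverse. Therefore
\begin{equation}\label{eqn:step}
H\sF_n\cong\tau\boxtimes\sF_{n+1}
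\end{equation}
over $k$ for $0\le n<r$. The functor $H[1]$ is exact and faithful on the subquotients of these $\sF_n$, so their lengths over $k$ are non-decreasing as well. As $\sF_r$ is simple, all of them are simple.

The functor $\Theta\sM=s^*(\det\tau^\vee\otimes(\det V*\sM_U))$ is an autoequivalence of the perverse sheaves on $\Bun$ and commutes with $H$. By \eqref{eqn:period}, $\sF_r\cong\Theta\sF_0$. Setting $\sF_{n+jr}=\Theta^j\sF_n$, we obtain \eqref{eqn:step} for every $n\in\mathbb Z$.

\emph{Step 5.} It remains to check equivariance. Through $H^m\sF_n\cong\tau^{\boxtimes m}\boxtimes\sF_{n+m}$, the group $S_m$ acts on the simple object $\sF_{n+m}$ by a character. For fixed $n$, these characters are compatible with the inclusions of symmetric groups. So they are all trivial or all equal to the sign. In the second case, restriction to the diagonal of $U^{r+1}$ gives
\[
0=\textstyle\bigwedge^{r+1}V*(\sF_n)_U\cong\operatorname{Sym}^{r+1}\tau\boxtimes\sF_{n+r+1}\ne0 .
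\]
This contradiction finishes the proof.
\end{proof}

\section{Automorphic forms with modulus}\label{sec:forms}
We now construct complexes to which the criterion applies. Until \S\ref{sec:kernels}, we fix a field $\kappa$ with $q$ elements and a point $b\in B(\kappa)$, and we omit $b$ from the notation.

\subsection{Parameters of eigenfunctions}
Let $K$ be the function field of the curve $X$. Let $K_1(D)$ be the group of integral adelic matrices in $\GL_r$ whose last row is $(0,\dots,0,1)$ modulo $D$. Then
\[
\Bun(\kappa)=\GL_r(K)\backslash\GL_r(\mathbb A)/K_1(D).
\]
Let $\TT$ be the tensor product of the spherical Hecke algebras at the closed points of $U$. We call a bundle \emph{bounded} if its consecutive Harder--Narasimhan slopes differ by at most $2g+\deg D$. In each degree, the bounded bundles form an open substack of finite type over $B$.

\begin{prop}\label{prop:param}
\begin{enumerate}
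\item Every nonzero $\TT$-eigenfunction on $\Bun(\kappa)$ has a semisimple parameter, of conductor at most $rD$.
\item If $\rho$ is irreducible, the functions with parameter $\rho$ are the $K_1(D)$-fixed vectors of a cuspidal representation. They form a nonzero space if and only if $\Art(\rho)\le D$, and a line if $\Art(\rho)=D$.
\item Cusp forms are supported on bounded bundles.
\end{enumerate}
\end{prop}
\begin{proof}
We use two theorems. The first is that cuspidal representations correspond bijectively to irreducible Weil sheaves, with matching Satake parameters and conductors \cite[VI.9, VII.5]{Laf}. The second is that a generic representation has a $K_1(D)$-fixed vector exactly when its conductor is at most $D$, and this vector is unique up to a scalar in case of equality \cite{JPSS}.

An eigenfunction is an automorphic form \cite[\S5]{BJ}. An irreducible quotient of the representation it generates is a subquotient of one induced from cuspidal representations $\pi_1,\dots,\pi_m$ \cite{Lan}. This provides the parameter. The induced representation has a $K_1(D)$-fixed vector. By the Iwasawa decomposition, $\pi_1\otimes\dots\otimes\pi_m$ has a vector fixed by all integral elements of the Levi subgroup which fix a certain linear form modulo $D$. This group contains a product of conjugates of the groups $K_1(D)$ of the factors. Hence each $\pi_i$ has conductor at most $D$, which proves (1).

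If an eigenfunction has a nonzero constant term, we consider a minimal parabolic subgroup with this property and find that its parameter is reducible. So (2) follows from the two theorems and strong multiplicity one \cite{PS}.

If $E$ is not bounded, then $H^1(X,\mathcal Hom(E/E_1,E_1)(-D))=0$ for a step $E_1$ of its Harder--Narasimhan filtration. The corresponding constant term at $E$ is then the integral of a constant function. This proves (3).
\end{proof}

\begin{lem}\label{lem:reduced}
An element $\theta\in\TT$ which kills every eigenfunction on $\Bun(\kappa)$ kills every function.
\end{lem}
\begin{proof}
The commutative algebra $\TT$ acts on $L^2(\Bun(\kappa))$ by bounded operators and is stable under adjoints and transposes. If $\theta$ acts nontrivially, there is a finitely supported $\phi_0$ with $\theta^t\phi_0\ne0$. By the spectral theorem, the closure of $\TT\phi_0$ is $L^2(\mu)$ for a measure $\mu$ on the characters of $\TT$, with $\phi_0$ corresponding to $1$. Orthogonal projection gives a $\TT$-linear map from the space $M$ of finitely supported functions to $L^2(\mu)$.

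Both $\TT$ and $M$ have countable dimension. Hence, for almost every $\chi$, evaluation at $\chi$ is a well-defined nonzero $\chi$-eigenvector in the dual of $M$. We choose such a $\chi$ with $\chi(\theta^t)\ne0$. The dual of $M$ is the space of all functions, so we have found an eigenfunction which $\theta$ does not kill.
\end{proof}

\subsection{The averaging operators}
Let $\widetilde\sH^n$ classify the points of $\sH^n$ together with a complete flag of subsheaves of $E/E'$. It maps to $U^n$ and to $\sH^n$. Laumon's sheaf $\sL_n$ on $\sH^n$ is the $S_n$-invariant part of the direct image of the pull-back of $(\tau^\vee)^{\boxtimes n}$. We define
\[
A_n\phi(E)=\sum_{E'\subset E}t_{\sL_n}(E'\subset E)\,\phi(E').
\]
Then $A_n$ is given by an element of $\TT$, and for $\phi$ with parameter $\rho$ one has
\begin{equation}\label{eqn:RS}
\sum_{n\ge0}A_n\phi\cdot u^n=L(U,\tau^\vee\otimes\rho,u)\,\phi .
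\end{equation}
This is a local identity at the points of $U$: under the Satake isomorphism, it is Cauchy's formula for Schur polynomials. See \cite[\S3]{Lau1} and \cite[\S10]{FGV}.

\begin{prop}\label{prop:identity}
There is an integer $n_0$, depending only on $r$, $g$ and $\deg D$, with the following property. Suppose that $\tau$ is geometrically irreducible, $\Art(\tau)\le D$ and $n\ge n_0$. Then:
\begin{enumerate}
\item $A_n$ acts by a nonzero scalar on the functions with parameter $\tau$;
\item $q^r\,T_ZA_n=t_{\tau^{(r)}}(Z)\,A_{n+r}$ on all functions, for every $Z\in U^{(r)}(\kappa)$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\rho$ be semisimple of rank $r$ and conductor at most $rD$. By the Grothendieck--Ogg--Shafarevich formula, $\dim H^1_c(U_{\ov\kappa},\tau^\vee\otimes\rho)$ is less than some $n_0$ which depends only on $r$, $g$ and $\deg D$. The group $H^0_c$ vanishes since $U$ is affine.

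Suppose that $\rho$ is not a constant twist of $\tau$. As the ranks agree, $H^2_c$ vanishes too. So the $L$-function in \eqref{eqn:RS} is a polynomial of degree less than $n_0$. Both sides of (2) then kill the functions with parameter $\rho$.

Suppose that $\rho=\tau\otimes z^{\deg}$. The $L$-function is $P(zu)/(1-qzu)$, where
\[
P(u)=\det(1-u\Fr\mid H^1_c(U_{\ov\kappa},\End\tau)).
\]
The sheaf $\End\tau$ is pure of weight zero, so this $H^1_c$ has weights at most one. Hence $P(1/q)\ne0$. For $n\ge n_0$, the operator $A_n$ acts by $P(1/q)(qz)^n$, which proves (1). The operator $T_Z$ acts by $z^r\,t_{\tau^{(r)}}(Z)$, so the two sides of (2) agree in this case as well.

By Proposition~\ref{prop:param}(1), we have checked (2) on all eigenfunctions. We conclude by Lemma~\ref{lem:reduced}.
\end{proof}

\subsection{The averaging kernels}\label{sec:kernels}
We return to the family $X\to B$. The sheaf $\sL_n$ is defined over $B$, compatibly with base change. The map $\sH^n\to\Bun\times\Bun$ which sends $E'\subset E$ to $(E,E')$ is schematic and of finite type. Let $\sA_n$ be the direct image of $\sL_n$ with compact supports. Its trace function $a_n$ is the kernel of $A_n$:
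\begin{equation}\label{eqn:kernel}
A_n\phi(E)=\sum_{E'\in\Bun_b(\kappa)/\cong}\frac{a_n(E,E')}{|\Aut(E')|}\,\phi(E').
\end{equation}
For $E'\in\Bun(B)$, let $\sA_n(-,E')$ be the complex on $\Bun$ obtained by fixing the second variable.

\begin{cor}\label{cor:virtual}
Let $\tau$ be fibrewise irreducible, with conductor at most $D$ on every closed fibre. Let $n\ge n_0$. Suppose that a simple perverse sheaf $\sG$ has nonzero coefficient in the class of $\sA_{n+r}(-,E')$. Then $\tau^{(r)}\boxtimes\sG$ is a constituent of $T^{(r)}\sA_n(-,E')(-r)$ on $U^{(r)}_\circ\times\Bun$.
\end{cor}
\begin{proof}
By Proposition~\ref{prop:identity}(2), \eqref{eqn:kernel} and (P1), we have
\[
[T^{(r)}\sA_n(-,E')(-r)]=[\tau^{(r)}\boxtimes\sA_{n+r}(-,E')]
\]
on every open substack of finite type. By Lemma~\ref{lem:twist}, the functor $\tau^{(r)}\boxtimes(-)$ takes distinct simple objects to distinct simple objects. So $\tau^{(r)}\boxtimes\sG$ has nonzero coefficient on the right.
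\end{proof}

\section{The reciprocity law with modulus}\label{sec:rec}
We can now prove the results stated in the introduction.

\subsection{Existence of eigensheaves}

\begin{proof}[Proof of Theorem~\ref{thm:main-1}]
Assume (2). By (P4) and (P1), for every closed point $b$ in a dense open subset of $B$, the function $\phi_\sF$ is nonzero over some finite extension of $k(b)$. Proposition~\ref{prop:param}(2) gives $\Art(\tau_b)\le D_b$, and (P4) gives (1).

Assume (1). Let $B_0\subset B$ be a dense open subset over which all fibres of $\tau$ have conductor at most $D$. Fix $n\ge n_0$. For $b\in B_0(\kappa)$, there is a cusp form $\phi\ne0$ with parameter $\tau_b$. It is an eigenvector for $E\mapsto E(-s(b))$, so $\phi(E)\ne0$ for some $E$ with $0\le\deg E<r$. By Proposition~\ref{prop:identity}(1) and \eqref{eqn:kernel}, we have $a_{n+r}(E,E')\ne0$ for some $E'$ in the support of $\phi$.

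Both $E$ and $E'$ are bounded. Hence all these pairs lie in a single open substack $[Y/\GL_N]$ of $\Bun\times\Bun$, and they lift to $Y(\kappa)$. We stratify $Y$ by smooth connected subschemes on which $\sA_{n+r}$ has lisse cohomology sheaves. We shrink $B_0$ so that all strata are flat over it. Some stratum contains a point $y$ over $B_0$ with $a_{n+r}(y)\ne0$.

By prime avoidance, we can cut this stratum at $y$ by part of a regular system of parameters which is also a system of parameters of the fibre. This gives a smooth connected $B'$ through $y$ with a dominant quasi-finite map $\nu\colon B'\to B_0$. It carries two bundles $E,E'\in\Bun(B')$. The class of $\sA_{n+r}(E,E')$ is a nonzero virtual lisse sheaf on $B'$, and therefore remains nonzero on every dense open subset. It follows that some simple perverse sheaf $\sG'$, whose support dominates $B'$, has nonzero coefficient in the class of $\sA_{n+r}(-,E')$.

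By Corollary~\ref{cor:virtual}, $\tau^{(r)}\boxtimes\sG'$ is a constituent of $T^{(r)}\sA$ for a complex $\sA$ over $B'$. The functor $\nu_!$ commutes with $T^{(r)}$ and with $\tau^{(r)}\boxtimes(-)$. Over a dense open subset of $B$, the map $\nu$ is finite and $\nu_!$ is perverse exact. Let $\sG$ be a constituent of $\nu_!\sG'$ whose support dominates $B$. Then $\tau^{(r)}\boxtimes\sG$ is a constituent of $T^{(r)}\nu_!\sA$. Proposition~\ref{prop:criterion} now gives (2).
\end{proof}

\subsection{Agreement with the Langlands correspondence on the fibres}

\begin{proof}[Proof of Theorem~\ref{thm:main-2}]
We make base changes freely.

\emph{Construction of the map.} Let $\tau$ be a model of an element of $\Loc_r(X|D)$. By (P4), we can assume that it is lisse and fibrewise irreducible, with conductor $D$ on every fibre. Let $\sF$ be an eigensheaf given by Theorem~\ref{thm:main-1}, and let $\sS$ be a constituent of $(\sF_0)_{\ov F}$. By Lemma~\ref{lem:model}, $\sS$ has a model $\sG$ which is a constituent of $\sF_0\otimes W^\vee$. Up to a shift, we have
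\[
T^{(r)}(\sF_{-r}\otimes W^\vee)\cong\tau^{(r)}\boxtimes(\sF_0\otimes W^\vee).
\]
By Proposition~\ref{prop:criterion}, $\sG$ is the degree zero part of a Hecke eigensheaf with eigenvalue $\tau$. By Proposition~\ref{prop:param}(2), its trace functions are multiples of the newforms with parameters $\tau_b$. So $\sS\in\Cusp_r(X|D)$.

Two models of $\tau_{\ov F}$ differ by a rank one sheaf on the base, and such a twist does not change the degree zero parts of the newforms. Lemma~\ref{lem:prop} therefore shows that $\sS$ depends only on $\tau_{\ov F}$. We set $\Aut^0_\tau=\sS$.

\emph{Injectivity.} The complex $H\sS$ has the form $\tau_{\ov F}\boxtimes\sP$ with $\sP\ne0$. It determines $\tau_{\ov F}$.

\emph{Surjectivity.} Let $\sS\in\Cusp_r(X|D)$, with model $\sF$ and representations $\pi_b$. Let $\rho_b$ be the parameter of $\pi_b$. It is geometrically irreducible, since every base change of $\pi_b$ is cuspidal. After a constant twist, it is a pure lisse sheaf.

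Choose an open substack $\sV\subset\Bun^1$ of finite type such that $H\sS$ is nonzero on $(U\times\sV)_{\ov F}$. Let $\sT$ be the restriction of $H\sF$ to $U\times\sV$. It depends only on the restriction of $\sF$ to an open substack of finite type. After shrinking $B$, that restriction is a shifted simple perverse sheaf, and every $\sT_b$ is pure.

By \eqref{eqn:param}, the trace function of $\sT_b$ over any $\kappa$ is the product of $t_{\rho_b}$ with a function on $\sV_b(\kappa)$. So the class of $\rho_b\boxtimes\sT_b$ is invariant under the transposition $\sigma$ of the two copies of $U_b$. By (P3), every geometric constituent $\sP$ of $\sT_b$ satisfies
\[
\rho_b\boxtimes\sP\cong\sigma^*(\rho_b\boxtimes\sP')
\]
for another constituent $\sP'$. Restricting the first variable to a point, we see that $\sP$ has the form $\rho_b\boxtimes\sP''$. Thus, for every geometric point $E$ of $\sV_b$, the cohomology sheaves of $\sT$ on $U_b\times\{E\}$ are lisse, and all their constituents are isomorphic to $\rho_b$.

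After a base change, there is a section $E\in\sV(B)$ such that some cohomology sheaf $\sL$ of $\sT|_{U\times\{E\}}$ is nonzero on the generic fibre. It is lisse on the closed fibres, so we can assume that it is lisse. By Lemma~\ref{lem:model} and (P4), we can assume that some $\sL\otimes W^\vee$ has a fibrewise irreducible constituent $\tau$. Then $\tau_b$ is geometrically isomorphic to $\rho_b$ for every closed point $b$, so it is a constant twist of $\rho_b$. In particular, $\Art(\tau)=D$. Lemma~\ref{lem:prop} now gives $\sS\cong\Aut^0_\tau$.
\end{proof}

\subsection{Curves over finite fields}

\begin{proof}[Proof of Corollary~\ref{cor:curves}]
We can assume that $\Art(\tau)\le D$. Let $\phi$ have parameter $\tau$. It has finite support in each degree. By Proposition~\ref{prop:identity}(1) and \eqref{eqn:kernel}, its degree zero part is a linear combination of functions $a_{n+r}(-,E')$.

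By Corollary~\ref{cor:virtual} and Proposition~\ref{prop:criterion}, every simple perverse sheaf with nonzero coefficient in the class of $\sA_{n+r}(-,E')$ belongs to a Hecke eigensheaf. So $\phi$ agrees with a linear combination of functions $\phi_\sF$ on the bounded bundles of degree zero. Both are cusp forms, so they agree in degree zero. Their difference vanishes in all large degrees by Proposition~\ref{prop:identity}(1). As it is an eigenvector for $E\mapsto E(-s)$, it is zero. This proves (1).

Suppose that $\Art(\tau)=D$. The simple summands of $(\sF_d)_{\ov k}$ are defined over a finite extension of $k$, and they belong to Hecke eigensheaves by Proposition~\ref{prop:criterion}. By Proposition~\ref{prop:param}(2) and Lemma~\ref{lem:prop}, they are all isomorphic. But the geometric summands of a simple perverse sheaf over a finite field are pairwise non-isomorphic. Hence $\sF_d$ is geometrically simple.

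The same argument shows that, over any finite extension $\kappa$, the degree $d$ part of any other eigensheaf with eigenvalue $\tau$ is a constant twist of $\sF_d$. By (1), applied over $\kappa$, some eigensheaf has a nonzero trace function on $\Bun(\kappa)$. Hence so does $\sF$. This proves (2).
\end{proof}

\end{document}
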